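\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}
\newcommand{\cU}{\mathcal U}
\newcommand{\cM}{\mathcal M}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Diff}{Diff}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corr}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rema}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Density of hyperbolicity for circle cocycles]{Density of hyperbolicity for cocycles of circle diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over any non-atomic ergodic system, and in all the usual regularity classes, a dense set of cocycles of circle diffeomorphisms has no ergodic measure with zero fiber Lyapunov exponent. For forced circle maps, such as the forced Arnold family, it is enough to perturb the forcing term. Outside countably many hypersurfaces of forcing terms, the hyperbolic parameters have positive measure in every interval. This extends A.~Avila's density theorem from $SL(2,\RR)$ to the group of circle diffeomorphisms.
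\end{abstract}

\maketitle

\section{Introduction and main result}

Throughout the paper $X$ is a compact metric space, $f$ is a homeomorphism of $X$, and $\mu$ is an ergodic $f$-invariant probability measure without atoms. We write $\TT=\RR/\ZZ$. A \emph{cocycle of circle diffeomorphisms} is a continuous map $g:x\mapsto g_x$ from $X$ to $\Diff^1_+(\TT)$. It acts on $X\times\TT$ by
$$F(x,y)=(f(x),g_x(y)).$$
Examples include random compositions of circle diffeomorphisms, quasiperiodically forced oscillators, and the projective actions of $SL(2,\RR)$-cocycles.

Let $\cM(g)$ be the set of ergodic $F$-invariant probability measures which project to $\mu$. The \emph{fiber Lyapunov exponent} of $m\in\cM(g)$ is
$$\lambda(m)=\int\ln g_x'(y)\,dm(x,y).$$
We call $g$ \emph{hyperbolic} if
$$L(g):=\inf_{m\in\cM(g)}|\lambda(m)|>0 .$$

\begin{rema}\label{linear}
For the projective action of an $SL(2,\RR)$-cocycle, $L(g)$ is twice the usual Lyapunov exponent, by the Oseledets theorem. For a single circle diffeomorphism, the analogous condition says that it is Morse--Smale.
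\end{rema}

It is classical that Morse--Smale diffeomorphisms of the circle are dense. We study the corresponding problem for cocycles: with $(f,\mu)$ fixed, can every cocycle be approximated by hyperbolic ones in a given regularity class?

What is known depends on the base. When it is random or hyperbolic, the vanishing of exponents forces strong invariance properties. See P.~Baxendale \cite{Ba}, H.~Crauel \cite{Cr} and D.~Malicet \cite{Ma} for random compositions, and the invariance principle of A.~Avila and M.~Viana \cite{AV}.

Over a quasiperiodic base the situation is different, since KAM theory produces many cocycles conjugate to rotations (M.~Herman \cite{He}). Here T.~J\"ager \cite{Ja} obtained non-zero exponents for large sets of parameters in certain open sets of families. Much of the work concerns \emph{mode-locking}, that is, local constancy of the fibered rotation number \cite{BJ}. Its density in the $C^0$ topology was proved by J.~Wang, Q.~Zhou and T.~J\"ager \cite{WZJ} for generic frequencies, and by Z.~Zhang \cite{Zh} for a large class of strictly ergodic bases. Jian Wang and Z.~Zhang \cite{WZ} extended this to topologies which are smooth along the fibers but only $C^0$ along the base. For a local result near rotations in the analytic category see \cite{KWYZ}.

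Over an arbitrary base, the rotation number was recently studied in \cite{GK,DGK}. The density problem in high regularity was solved for $SL(2,\RR)$ by A.~Avila \cite{Av}, whose paper is the closest to this one. To our knowledge it has remained open for nonlinear fiber maps.

\subsection{Main result for circle cocycles}
For a function $v:X\to\RR$ we denote by $g+v$ the cocycle $y\mapsto g_x(y)+v(x)$. We say that $g$ is \emph{rigid} if $g_x$ is a rotation for $\mu$-almost every $x$. The following definition is adapted from \cite{Av}.

\begin{definition}
A \emph{regularity class} is a topological vector space $V$, continuously and densely included in $C(X,\RR)$, which contains the constants. A topological space $\mathfrak B$ of cocycles is \emph{ample} if
\begin{enumerate}
\item the non-rigid cocycles are dense in $\mathfrak B$;
\item for some regularity class $V$ and every $g\in\mathfrak B$, the map $v\mapsto g+v$ sends $V$ continuously into $\mathfrak B$.
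\end{enumerate}
\end{definition}

\begin{rema}
The spaces of H\"older, $C^r$, $C^\infty$, Gevrey and real-analytic cocycles over a manifold are ample. So are the spaces of analytic cocycles over a torus with a fixed strip of analyticity. For (1), add a small multiple of $\sin2\pi y$ to a rigid cocycle.
\end{rema}

\begin{thm}\label{main}
Hyperbolic cocycles are dense in every ample space $\mathfrak B$.
\end{thm}

Hyperbolicity determines the dynamics on almost every fiber.

\begin{corr}\label{MS}
For every hyperbolic $g$, hence for a dense set of $g\in\mathfrak B$, the set $\cM(g)$ is finite and there is $q\ge1$ with the following property. For $\mu$-almost every $x$ there are two interlaced sets $\mathcal A_x,\mathcal R_x\subset\TT$ of $q$ points each, with $g_x\mathcal A_x=\mathcal A_{f(x)}$ and $g_x\mathcal R_x=\mathcal R_{f(x)}$. Every $y\notin\mathcal R_x$ is exponentially asymptotic in forward time to a point of $\mathcal A_x$. Every $y\notin\mathcal A_x$ is exponentially asymptotic in backward time to a point of $\mathcal R_x$.
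\end{corr}

\subsection{Forced circle maps}
The standard nonlinear example is the forced Arnold family \cite{DGO},
\begin{equation}\label{arnold}
y\mapsto y+\frac{\kappa}{2\pi}\sin2\pi y+v(x)+\theta,\qquad 0<\kappa<1 .
\end{equation}
Here the shape of the fiber map is prescribed, and one may only change the forcing term $v$ and the parameter $\theta\in\RR$. They play the roles of the potential and the energy of a Schr\"odinger operator. Such perturbations suffice, and their effect is at least polynomial in their size.

\begin{thm}\label{forcing}
Let $g$ be non-rigid, $V$ a regularity class and $I\subset\RR$ a non-empty open interval. There are $a\in V$, $c>0$ and an integer $k\ge0$ such that, for all small real $\sigma\ne0$,
$$L(g+\sigma a+\theta)\ge c|\sigma|^k$$
for all $\theta$ in a subset of $I$ of Lebesgue measure at least $c|\sigma|^k$.
\end{thm}

\begin{thm}\label{typical}
Let $g$ be non-rigid and let $V$ be a regularity class which is a Banach space. For every $v\in V$ outside a countable union of $C^\infty$ hypersurfaces, each open interval contains a positive measure set of $\theta$ for which $g+v+\theta$ is hyperbolic. In particular, this holds for a residual and prevalent set of $v$.
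\end{thm}

Prevalence is meant in the sense of \cite{HSY}. The last assertion is the analogue of Avila's prevalence theorem for Schr\"odinger cocycles \cite[Theorem 3]{Av}. Both theorems apply to \eqref{arnold} with analytic forcing over any ergodic translation of a torus, skew-shift or nilsystem. No arithmetic or smallness condition is needed.

\subsection{Difficulty of the proof, new ingredients and some remarks}
Avila's proof uses two properties of linear cocycles. Their Lyapunov exponent is pluriharmonic on a domain of complex perturbations, and Kotani theory gives density in the $C^0$ topology \cite{AD}. A local regularization formula then passes from $C^0$ to higher regularity. In our setting the fiber maps need not extend to any complex domain. Moreover, there may be infinitely many ergodic measures, and we must control all their exponents at once.

We replace the Lyapunov exponent by a \emph{complex rotation number} $\tau$, a holomorphic function of a complex forcing term. For a single diffeomorphism this is the modulus of a torus introduced by V.~I.~Arnold \cite{VA}. For cocycles we define it by a resolvent formula, of the kind used for effective conductivities by K.~Golden and G.~Papanicolaou \cite{GP}.

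The key step is Theorem \ref{yoccoz}: the boundary value of $\im\tau$ is bounded by a constant times $|\lambda(m)|$, for \emph{every} ergodic measure $m$. For the periodic orbits of one analytic diffeomorphism, a sharp inequality of this type is due to X.~Buff and N.~Goncharuk \cite{BG}, who modelled it on the Yoccoz inequality. They use the annuli given by linearizing coordinates. We use test functions obtained by smoothing the invariant measure.

We then apply Avila's half-disc construction to $\tau$, allowing bounded measurable perturbations. With these one can steer orbits along the columns of a tower, which takes the place of Kotani theory. Towers were used for bounded measurable linear cocycles by O.~Knill \cite{Kn}.

The hypotheses of Theorem \ref{forcing} cannot be dropped. If $g$ is rigid then $L(g+v)=0$ for all $v$. If $\mu$ were carried by a fixed point, an elliptic M\"obius map would be a counterexample. Note also that $\mu$ is fixed: zero exponents can persist when the projection of the measure is allowed to vary \cite{GIKN}. Finally, our hyperbolicity is not uniform, and we make no claim about the density of mode-locking in high regularity. As observed in \cite{Zh}, the results of \cite{GSV} suggest that the latter fails for several frequencies.

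\subsection{Organization of the paper}
Section \ref{sec tau} constructs $\tau$, and Section \ref{sec yoccoz} compares it with the Lyapunov exponents. Section \ref{sec meas} treats measurable forcing terms. Section \ref{sec reg} contains the regularization argument, and Section \ref{sec proofs} deduces Theorems \ref{main}--\ref{typical}. Corollary \ref{MS} is proved in the appendix.

\section{The fibered rotation number and its complexification}\label{sec tau}

\subsection{Notation and the real rotation number}
Fix a cocycle $g$ and $K\ge1$ such that $K^{-1}\le g_x'\le K$. We also write $g_x$ for the lift to $\RR$ with $g_x(0)\in[0,1)$. It is Borel in $x$, and $|g_x(y)-y|\le2$.

Let $L^\infty_\RR$ and $L^\infty_\CC$ be the real and complex spaces $L^\infty(\mu)$, with norm $\norm{\cdot}$. Their elements are represented by bounded Borel functions. For $v\in L^\infty_\RR$ we define the skew product $F_v$, the set $\cM(g+v)$ and the exponents as before. We use two standard facts \cite[\S\S1.4--1.5]{LA}. The set $\cM(g+v)$ is non-empty, and the conditional measures of any $m\in\cM(g+v)$ satisfy $m_{f(x)}=(g_x+v(x))_*m_x$ almost everywhere.

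Let $G^n_{v,x}$ be the composition of the lifts $g_{f^k(x)}+v(f^k(x))$, $0\le k<n$. The function $G^n_{v,x}(y)-y$ varies by less than $1$ as $y$ varies. So Birkhoff's theorem gives, for $\mu$-almost every $x$ and all $y$,
\begin{equation}\label{rho}
\lim_{n\to\infty}\frac{G^n_{v,x}(y)-y}{n}=\int\big(g_x(z)+v(x)-z\big)\,dm(x,z)=:\rho(v).
\end{equation}
The left side shows that the \emph{fibered rotation number} $\rho(v)$ does not depend on $m\in\cM(g+v)$ and is non-decreasing in $v$.

\subsection{Definition of $\tau$}
Put
$$\cU=\{u\in L^\infty_\CC:\ \operatorname{ess\,inf}\im u>0\}.$$
Let $\Omega=X\times[0,1]\times\TT$, with coordinates $(x,s,y)$ and measure $d\mu\,ds\,dy$. We write $\EE$ for the integral over $\Omega$, and $\langle\phi,\eta\rangle=\EE[\phi\bar\eta]$. Let $H\subset L^2(\Omega)$ be the subspace of functions with zero mean in $y$, and $P$ the orthogonal projection onto $H$.

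The operator $\partial_s$, with the boundary condition $\phi(x,1,y)=\phi(f(x),0,y)$, generates the suspension flow of $f$, so it is skew-adjoint. Therefore
$$A=\partial_s\partial_y^{-1}$$
is self-adjoint on $H$. Indeed, it is the direct sum of the operators $(2\pi ik)^{-1}\partial_s$ over the Fourier modes $k\neq0$ in $y$. Its domain consists of the $\eta\in H$ for which $\partial_y^{-1}\eta$ is in the domain of $\partial_s$.

For $u\in\cU$ define functions on $\Omega$ by
$$p=\frac1{(1-s)g_x'(y)+s},\qquad b_u=\big(g_x(y)-y+u(x)\big)\,p .$$
Note that $K^{-1}\le p\le K$ and $\int_\TT p^{-1}dy=1$. If $\im u\ge\delta>0$, then $\im\langle(A+Pb_u)\eta,\eta\rangle\ge\delta K^{-1}\langle\eta,\eta\rangle$, and the adjoint satisfies the opposite inequality. Thus $A+Pb_u$ is invertible on $H$, and
\begin{equation}\label{resolvent}
\norm{(A+Pb_u)^{-1}}\le K/\delta .
\end{equation}

\begin{definition}
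For $u\in\cU$ let $\phi_u=-(A+Pb_u)^{-1}P(b_u)$ and $h_u=1+\phi_u$. The \emph{complex rotation number} is
$$\tau(u)=\EE[b_uh_u].$$
\end{definition}

\begin{rema}
The defining equation $A\phi_u+P(b_uh_u)=0$ means $\partial_sh_u+\partial_y(b_uh_u)=0$. So $h_u$ is a complex invariant density for the field $\partial_s+b_u\partial_y$, and $\tau(u)$ is its mean velocity. For real $u$ this field is a suspension of $g+u$.
\end{rema}

Let $\eta$ be in the domain of $A$. Pair the defining equation with $\eta$, and use that $A\eta$ is orthogonal to the constants. This gives
\begin{equation}\label{identity}
\tau(u)=\langle h_u,A\eta\rangle+\langle b_uh_u,1+\eta\rangle .
\end{equation}
For $\eta=\phi_u$ the first term is real, so
\begin{equation}\label{area}
\im\tau(u)=\EE\big[\im u\cdot p\,|h_u|^2\big].
\end{equation}

\subsection{Holomorphicity, positivity and continuity}

\begin{lemma}\label{basic}
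The function $\tau$ is holomorphic on $\cU$, and:
\begin{enumerate}
\item $\im\tau(u)\ge\int\im u\,d\mu$;
\item if $\norm u\le M$ and $\im u\ge\delta>0$, then $|\tau(u)|\le C(K,M)/\delta$;
\item if $\norm{u_n}\le M$, $\im u_n\ge\delta>0$ and $u_n\to u$ almost everywhere, then $\tau(u_n)\to\tau(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The map $u\mapsto b_u$ is affine and bounded, so holomorphicity and (2) follow from \eqref{resolvent}. Since $\int_\TT h_u\,dy=\int_\TT p^{-1}dy=1$, the Cauchy--Schwarz inequality gives $\int_\TT p|h_u|^2dy\ge1$. Together with \eqref{area} this proves (1). For (3), write
$$\phi_{u_n}-\phi_u=-(A+Pb_{u_n})^{-1}P\big((b_{u_n}-b_u)h_u\big).$$
The right side tends to $0$ in $L^2$, by \eqref{resolvent} and dominated convergence.
\end{proof}

\begin{lemma}\label{harnack}
There is an absolute constant $C_0$ with the following property. If $v\in L^\infty_\RR$, $t>0$, $\norm{u-v}\le2t$ and $\im u\ge t/2$, then
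$$C_0^{-1}\im\tau(v+it)\le\im\tau(u)\le C_0\im\tau(v+it).$$
\end{lemma}

\begin{proof}
The point $(1-z)(v+it)+zu$ lies in $\cU$ whenever the distance from $z\in\CC$ to $[0,1]$ is less than $1/6$. On this fixed domain $\im\tau$ is a positive harmonic function of $z$, so Harnack's inequality applies.
\end{proof}

\section{A Yoccoz type estimate}\label{sec yoccoz}

For $v\in L^\infty_\RR$ define
$$\Lambda(v)=\limsup_{t\to0^+}\im\tau(v+it).$$

\begin{thm}\label{yoccoz}
Let $v\in L^\infty_\RR$.
\begin{enumerate}
\item For $0<t\le1$ we have $|\tau(v+it)-\rho(v)|^2\le2K^2\im\tau(v+it)$.
\item For every $m\in\cM(g+v)$,
$$\limsup_{t\to0^+}\frac{|\tau(v+it)-\rho(v)|^2}{\im\tau(v+it)}\le2K^5|\lambda(m)| .$$
\end{enumerate}
\end{thm}

Since $\im\tau\le|\tau-\rho|$, the theorem has the following three consequences:
\begin{gather}
\im\tau(v+it)\le2K^2\quad\text{for }0<t\le1,\label{bounded}\\
\Lambda(v)=0\ \Longrightarrow\ \lim_{t\to0^+}\tau(v+it)=\rho(v),\label{real}\\
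\Lambda(v)\le2K^5L(g+v).\label{gap}
\end{gather}

\subsection{Test functions}
An approximate semi-conjugacy to a cocycle of rotations confines $\tau$ to a disc tangent to the real axis.

\begin{lemma}\label{test}
Let $\Psi_x:\RR\to\RR$ be a measurable family of uniformly Lipschitz functions, such that $\Psi_x(y)-y$ is $1$-periodic and uniformly bounded. Let $v,c\in L^\infty_\RR$ and put
$$\Delta_x(y)=\Psi_{f(x)}\big(g_x(y)+v(x)\big)-\Psi_x(y)-c(x).$$
Then for all $t>0$,
$$\frac{|\tau(v+it)-\int c\,d\mu|^2}{\im\tau(v+it)}\le K\int_X\int_\TT\Big(\frac{\Delta_x^2}{t}+t\,(\Psi_x')^2\Big)dy\,d\mu .$$
\end{lemma}

\begin{proof}
Write $u=v+it$, $b=b_u$ and $h=h_u$. For fixed $x$ introduce the coordinate
$$\zeta=(1-s)g_x(y)+sy-sv(x).$$
The map $(s,y)\mapsto(s,\zeta)$ is a $C^1$ diffeomorphism, and
\begin{equation}\label{zeta}
\partial_y\zeta=p^{-1},\qquad \partial_s\zeta+b\,\partial_y\zeta=it .
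\end{equation}
Define
\begin{align*}
\Theta(x,s,\zeta)&=(1-s)\Psi_x(g_x^{-1}\zeta)+s\big(\Psi_{f(x)}(\zeta+v(x))-c(x)\big),\\
W(x,s,y)&=\Theta(x,s,\zeta)+sc(x)-y .
\end{align*}
The function $W$ is real, bounded, periodic in $y$ and uniformly Lipschitz in $(s,y)$. Moreover,
$$W(x,1,y)=\Psi_{f(x)}(y)-y=W(f(x),0,y).$$
Hence $\eta=\partial_yW$ is in the domain of $A$, with $A\eta=P\partial_sW$, and $\EE[\partial_sW]=0$. It follows that $\langle h,A\eta\rangle=\EE[h\,\partial_sW]$. By \eqref{identity} and \eqref{zeta},
$$\tau(u)=\EE\big[h\big(\partial_sW+b(1+\partial_yW)\big)\big]=\int c\,d\mu+\EE\big[h(\Theta_s+it\Theta_\zeta)\big],$$
where the subscripts denote partial derivatives in the variables $(s,\zeta)$. The Cauchy--Schwarz inequality and \eqref{area} give
$$\Big|\tau(u)-\int c\,d\mu\Big|^2\le\im\tau(u)\cdot\EE\Big[\frac{\Theta_s^2+t^2\Theta_\zeta^2}{tp}\Big].$$
Now $p^{-1}dy=d\zeta$ and $\Theta_s=\Delta_x(g_x^{-1}\zeta)$. Therefore, integrating over one period,
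\begin{align*}
\int\Theta_s^2\,d\zeta&\le K\int\Delta_x^2\,dy,\\
\int\Theta_\zeta^2\,d\zeta&\le(1-s)K\int(\Psi_x')^2dy+s\int(\Psi_{f(x)}')^2dy .
\end{align*}
Integrate in $s$ and $x$, and use the invariance of $\mu$.
\end{proof}

\subsection{The choice of widths}
We shall spread each point of an orbit over a short interval. The widths should follow the derivative up to a bounded error, and should be large most of the time.

\begin{lemma}\label{widths}
Let $a_0,\dots,a_{n-1}\in[K^{-1},K]$. Put $J_0=1$, $J_k=a_0\cdots a_{k-1}$, and for $0\le k\le n$,
$$Q_k^-=\sum_{j=0}^kJ_j^{-1},\qquad Q_k^+=\sum_{j=k}^nJ_j^{-1},\qquad \ell_k=J_k\min(Q_k^-,Q_k^+).$$
Then $\ell_0=\ell_n=1$, $\ 1\le\ell_k\le(n+1)K^n$, $\ |\ell_{k+1}-a_k\ell_k|\le K$, and
$$\sum_{k=0}^n\frac1{\ell_k}\le2+2\ln Q_n^-+\ln J_n .$$
\end{lemma}

\begin{proof}
The first two assertions are immediate. When $k$ increases by one, $\min(Q^-_k,Q^+_k)$ changes by an amount between $-J_k^{-1}$ and $J_{k+1}^{-1}$. Multiplying by $J_{k+1}$ gives $-a_k\le\ell_{k+1}-a_k\ell_k\le1$.

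Next, $\ell_k^{-1}\le J_k^{-1}/Q_k^-+J_k^{-1}/Q_k^+$. For $k\ge1$ we have
$$J_k^{-1}/Q_k^-=1-Q_{k-1}^-/Q_k^-\le\ln(Q_k^-/Q_{k-1}^-).$$
So the first terms add up to at most $1+\ln Q_n^-$. In the same way the second terms add up to at most $1+\ln(Q_0^+/Q_n^+)=1+\ln(Q_n^-J_n)$.
\end{proof}

\subsection{Proof of Theorem \ref{yoccoz}}
For $z\in\RR$ and $0<r\le1$, let $\psi_{z,r}$ be the function with $\psi_{z,r}(y+1)=\psi_{z,r}(y)+1$ and
$$\psi_{z,r}(y)=z+\min\Big(1,\frac{y-z}{r}\Big)\quad\text{for }z\le y\le z+1 .$$
It depends only on $z$ modulo $1$. Also $|\psi_{z,r}(y)-y|\le1$ and $\int_\TT(\psi_{z,r}')^2dy=1/r$.

Fix $m\in\cM(g+v)$ and $n\ge1$. For $\omega=(x,z)$ write $g'(\omega)=g_x'(z)$, and let $\ell_k(\omega)$ be given by Lemma \ref{widths} with $a_k=g'(F_v^k\omega)$. Put $w_k=\ell_k\circ F_v^{-k}$. Then
\begin{equation}\label{wk}
w_0=w_n=1,\qquad |w_{k+1}(F_v\omega)-g'(\omega)w_k(\omega)|\le K .
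\end{equation}
For $t>0$ such that $tw_k\le1$ everywhere, define
$$\Psi_x=\frac1n\sum_{k=0}^{n-1}\int\psi_{z,\,tw_k(x,z)}\,dm_x(z),\qquad c(x)=\int\big(g_x(z)+v(x)-z\big)dm_x(z).$$
These satisfy the hypotheses of Lemma \ref{test}, and $\int c\,d\mu=\rho(v)$ by \eqref{rho}.

Given $k$ and $\omega=(x,z)$, write $z'=g_x(z)+v(x)$, $w=w_k(\omega)$ and $w'=w_{k+1}(F_v\omega)$. The conditional measures are equivariant and $w_0=w_n$. Hence $\Delta_x$ is the average, over $k$ and $dm_x(z)$, of the periodic functions
$$d(y)=\psi_{z',tw'}\big(g_x(y)+v(x)\big)-\psi_{z,tw}(y)-(z'-z).$$
By Lemma \ref{test} and Jensen's inequality,
\begin{equation}\label{energy}
\frac{|\tau(v+it)-\rho(v)|^2}{\im\tau(v+it)}\le\frac Kn\sum_{k=0}^{n-1}\int\Big(\frac1t\int_\TT d^2\,dy+\frac1{w_k}\Big)dm .
\end{equation}
For $0\le\xi\le1/t$ we have
$$d(z+t\xi)=\min\Big(1,\frac{g_x(z+t\xi)-g_x(z)}{tw'}\Big)-\min\Big(1,\frac\xi w\Big).$$
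This is at most $1$ in absolute value, and it vanishes for $\xi\ge\max(w,Kw')$.

If $n=1$ then $w=w'=1$, every $t\le1$ is allowed, and $t^{-1}\int d^2dy\le K$. So the right side of \eqref{energy} is at most $K(K+1)$, which proves (1).

Now fix any $n$ and let $t\to0$. Put $\tilde w=w'/g'(\omega)$, so that $|w-\tilde w|\le K^2$ by \eqref{wk}. Then $t^{-1}\int d^2dy$ is uniformly bounded and converges to
$$\int_0^\infty\Big(\min\Big(1,\frac\xi{\tilde w}\Big)-\min\Big(1,\frac\xi w\Big)\Big)^2d\xi=\frac{(w-\tilde w)^2}{3\max(w,\tilde w)}\le\frac{K^4}{3w}.$$
By dominated convergence, the invariance of $m$ and Lemma \ref{widths}, the upper limit in (2) is at most
$$\frac{2K^5}{n}\int\sum_{k=0}^{n-1}\frac1{\ell_k}\,dm\le\frac{2K^5}{n}\int\big(2+2\ln Q_n^-+\ln J_n\big)\,dm .$$
Finally let $n\to\infty$, and write $\lambda=\lambda(m)$. By Birkhoff's theorem, $\frac1n\ln J_n\to\lambda$ and $\frac1n\ln Q_n^-\to\max(0,-\lambda)$, almost everywhere and boundedly. Since $2\max(0,-\lambda)+\lambda=|\lambda|$, this proves (2).\qed

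\section{Density of hyperbolicity for measurable forcing terms}\label{sec meas}

\begin{thm}\label{measurable}
If $g$ is not rigid, then $\Lambda$ does not vanish identically on any ball of $L^\infty_\RR$.
\end{thm}

\subsection{Strict monotonicity of the rotation number}

\begin{lemma}\label{strict}
Let $v,w\in L^\infty_\RR$ with $w\ge0$ and $\int w\,d\mu>0$. If $\Lambda(v+sw)=0$ for all $s\in[0,1]$, then $\rho(v+w)>\rho(v)$.
\end{lemma}

\begin{proof}
Otherwise $\rho(v+sw)=\rho(v)$ for all $s\in[0,1]$. For $t>0$ consider
$$T_t(z)=\tau(v+zw+it)-\rho(v),\qquad B_t=\frac{T_t}{T_t+i}.$$
These are holomorphic in a neighborhood of the closed upper half plane, where $\im T_t>0$ and $0<|B_t|<1$. By \eqref{real}, $B_t(s)\to0$ as $t\to0$ for each $s\in[0,1]$. The Poisson inequality and Fatou's lemma give
$$\ln|B_t(i)|\le\frac1\pi\int_0^1\frac{\ln|B_t(s)|}{1+s^2}\,ds\longrightarrow-\infty .$$
Hence $T_t(i)\to0$. But $\im T_t(i)\ge\int w\,d\mu$ by Lemma \ref{basic}(1), a contradiction.
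\end{proof}

\subsection{Invariant graphs}
An \emph{invariant graph} of $g+v$ is a measurable map $\gamma:X\to\TT$ with $g_x(\gamma(x))+v(x)=\gamma(f(x))$ almost everywhere. Its exponent is $\int\ln g_x'(\gamma(x))\,d\mu$.

\begin{lemma}\label{graph}
If $\Lambda$ vanishes on a neighborhood of $v$ in $L^\infty_\RR$, then every invariant graph of $g+v$ has exponent zero.
\end{lemma}

\begin{proof}
Let $\gamma$ be an invariant graph with exponent $\lambda\ne0$. For $r\in L^\infty_\RR$ put
$$w(x)=r(f(x))-\big(g_x(\gamma(x)+r(x))-g_x(\gamma(x))\big).$$
Then $\gamma+r$ is an invariant graph of $g+v+w$. Applying \eqref{rho} to the measures carried by the two graphs gives
$$\rho(v+w)-\rho(v)=\int(r\circ f-r)\,d\mu=0 .$$
So we obtain a contradiction with Lemma \ref{strict} if we can make $w$ positive almost everywhere and $\norm w$ arbitrarily small.

Let $r_0>0$ be so small that $|\ln g_x'(y)-\ln g_x'(y')|<|\lambda|/2$ whenever $|y-y'|\le r_0$. Put $\alpha(x)=e^{-\lambda/2}g_x'(\gamma(x))$, so that $\int\ln\alpha\,d\mu=\lambda/2$.

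If $\lambda<0$, take
$$r(x)=r_0\inf_{n\ge0}\big(\alpha(x)\cdots\alpha(f^{n-1}(x))\big)^{-1},$$
the empty product being $1$. By Birkhoff's theorem $0<r\le r_0$ almost everywhere. Also
$$0<g_x(\gamma(x)+r(x))-g_x(\gamma(x))<\alpha(x)r(x)\le r(f(x)).$$
Thus $0<w\le r_0$.

If $\lambda>0$, take
$$r(x)=-r_0\inf_{n\ge0}\alpha(f^{-1}(x))\cdots\alpha(f^{-n}(x)).$$
Then $-r_0\le r<0$ almost everywhere, and
$$g_x(\gamma(x))-g_x(\gamma(x)+r(x))>\alpha(x)|r(x)|\ge|r(f(x))| .$$
Thus $0<w\le Kr_0$. In both cases $r_0$ can be taken arbitrarily small.
\end{proof}

\subsection{Proof of Theorem \ref{measurable}}
Suppose that $\Lambda(v)=0$ whenever $\norm{v-v_0}<3\delta$. We shall construct an invariant graph that contradicts Lemma \ref{graph}.

A \emph{chain} of length $n$ over $x$ is a sequence $y_0,\dots,y_n\in\RR$ such that
$$\big|y_{k+1}-g_{f^k(x)}(y_k)-v_0(f^k(x))\big|<2\delta\quad\text{for }0\le k<n .$$
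By Lemma \ref{strict}, $\rho(v_0+\delta)>\rho(v_0)$. So the measure of
$$X_N=\{x:\ G^N_{v_0+\delta,x}(0)\ge G^N_{v_0,x}(0)+2\}$$
tends to $1$ as $N\to\infty$. If $x\in X_N$ and $y\in[0,1]$, then $G^N_{v_0+\theta,x}(y)$ sweeps an interval of length at least $1$ as $\theta$ runs through $[0,\delta]$. Hence, over a point of $X_N$, any real number can be joined to a lift of any point of $\TT$ by a chain of length $N$.

The set $R$ of points $x$ for which $g_x$ is not a rotation has positive measure. Fix $N$ so large that
$$E=X_N\cap f^N(X_N)\cap f^{-N}(R)$$
has positive measure. Since $\mu$ is ergodic and non-atomic, almost no point is periodic. So there is a set $B\subset E$ of positive measure whose first return time $n(x)$ is everywhere greater than $2N$.

For $x\in B$ with $n(x)<\infty$, a \emph{loop} is a chain of length $n=n(x)$ over $x$ with $y_0=0$ and $y_n\in\ZZ$. The loops form an open subset of $\RR^{n-1}\times\ZZ$. For each $y\in\TT$ there is a loop with $y_N=y$ modulo $1$. Indeed, we reach $y$ in the first $N$ steps because $x\in X_N$. We then follow the orbit of $g+v_0$ until time $n-N$. We return to $\ZZ$ in the last $N$ steps because $f^{n-N}(x)\in X_N$.

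We claim that the function
$$S_x=\sum_{k=0}^{n-1}\ln g'_{f^k(x)}(y_k)$$
is not constant on the set of loops. If it were, then by varying $y_N$ alone in the loops just constructed we would find that $g'_{f^N(x)}$ is locally constant on $\TT$. This is impossible, since $f^N(x)\in R$.

By continuity there are two loops $y^1(x)$, $y^2(x)$ with rational coordinates such that $S_x(y^1(x))<S_x(y^2(x))$. Taking the first such pair in a fixed enumeration makes them measurable in $x$. Almost every point of $X$ is uniquely of the form $f^k(x)$ with $x\in B$ and $0\le k<n(x)$. For $j=1,2$ put
$$\gamma_j(f^k(x))=y^j_k(x)\bmod1,\qquad v_j(f^k(x))=y^j_{k+1}(x)-g_{f^k(x)}(y^j_k(x)).$$
Then $\norm{v_j-v_0}\le2\delta$, and $\gamma_j$ is an invariant graph of $g+v_j$ with exponent $\int_BS_x(y^j(x))\,d\mu$. The two exponents are different, so one of them is not zero. This contradicts Lemma \ref{graph}.\qed

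\section{Regularization}\label{sec reg}

Let $\beta:\RR\to[0,1]$ be a $C^\infty$ function with compact support, not identically zero. For $v\in C(X,\RR)$ put
$$\Xi_\beta(v)=\int\beta(\theta)\Lambda(v+\theta)\,d\theta .$$
The integral makes sense because $\Lambda$ is bounded, by \eqref{bounded}, and is Borel on finite-dimensional affine subspaces.

\begin{thm}\label{regular}
The function $\Xi_\beta$ is $C^\infty$ on $C(X,\RR)$. If $g$ is not rigid, then for every $v\in C(X,\RR)$ there is $k\ge0$ with $D^k\Xi_\beta(v)\ne0$.
\end{thm}

Smoothness of averaged exponents was studied for $SL(2,\RR)$ in \cite{Av,AK}.

\subsection{Smoothness}
For $0<t\le1$ let
$$\xi(t,v)=\int\beta(\theta)\tau(v+\theta+it)\,d\theta .$$
The function $z\mapsto\im\tau(v+z)$ is positive and harmonic in the upper half plane. By Fatou's theorem and \eqref{bounded}, $\Xi_\beta(v)=\lim_{t\to0}\im\xi(t,v)$. The Cauchy--Riemann equations and integration by parts give
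$$\partial_t^j\xi(t,v)=(-i)^j\int\beta^{(j)}(\theta)\tau(v+\theta+it)\,d\theta,$$
which is bounded in $t$ by Theorem \ref{yoccoz}(1). Taylor's formula at $t=1$ therefore yields, for every $N$,
\begin{equation}\label{taylor}
\Xi_\beta(v)=\im\Big(\sum_{j=0}^N\frac{(-1)^j}{j!}\partial_t^j\xi(1,v)-\int_0^1\frac{(-t)^N}{N!}\partial_t^{N+1}\xi(t,v)\,dt\Big).
\end{equation}
Apply Lemma \ref{basic}(2) and the Cauchy estimates on the ball of radius $t/2$ about $v+\theta+it$. We get $\norm{D^j\tau(v+\theta+it)}\le C_jt^{-j-1}$, uniformly for bounded $v$ and $\theta$. So the integrand in \eqref{taylor} has locally bounded derivatives in $v$ up to order $N-1$, uniformly in $t$. Thus $\Xi_\beta$ is of class $C^{N-2}$ for every $N$.

\subsection{The half-disc formula}
We follow the construction in \cite[\S2]{Av}. Fix $v_0\in L^\infty_\RR$ and $0<\epsilon\le1$. For $a\in L^\infty_\CC$ with $\norm a<1/4$ put
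$$u(z,a)=v_0+\epsilon\big(z+(1-z^2)a\big).$$
Let $\mathbb D^+$ be the upper half of the unit disc, and $\Gamma$ the open upper half of the unit circle. We have
\begin{equation}\label{cone}
\tfrac12\epsilon\im z\le\im u(z,a)\le\tfrac32\epsilon\im z
\end{equation}
in each of the following cases:
\begin{itemize}
\item $z\in\Gamma$, because then $|1-z^2|=2\im z$;
\item $z\in\mathbb D^+$ and $a$ is real, because then $\im u=\epsilon(1-2a\re z)\im z$.
\end{itemize}
In both cases Lemma \ref{harnack}, with $v=\re u$ and $t=\epsilon\im z$, and \eqref{bounded} give $\im\tau(u(z,a))\le2K^2C_0$. Also $\im u(i/2,a)\ge3\epsilon/16$ for all $a$.

Let $\nu$ be the harmonic measure of $\mathbb D^+$ seen from $i/2$. On the diameter it is
\begin{equation}\label{nu}
d\nu(\theta)=\frac{6(1-\theta^2)}{\pi(1+4\theta^2)(4+\theta^2)}\,d\theta\le(1-\theta^2)\,d\theta .
\end{equation}
Define
$$\Phi(a)=\im\tau(u(i/2,a))-\int_\Gamma\im\tau(u(z,a))\,d\nu(z).$$

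\begin{lemma}\label{disc}
Let $a,a_n\in L^\infty_\RR$ have norm less than $1/4$.
\begin{enumerate}
\item The function $\sigma\mapsto\Phi(\sigma a)$ is real-analytic on a neighborhood of $[-1,1]$.
\item If $a_n\to a$ almost everywhere, then $\Phi(a_n)\to\Phi(a)$.
\item $0\le\Phi(a)\le C_0\int_{-1}^1\Lambda(u(\theta,a))(1-\theta^2)\,d\theta$.
\item If $\Phi(a)=0$, then $\Lambda(v_0+\epsilon a)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For complex $\sigma$ with $|\sigma|\norm a<1/4$, the functions $\sigma\mapsto\im\tau(u(z,\sigma a))$ are harmonic when $z\in\Gamma\cup\{i/2\}$. They are uniformly bounded for $z\in\Gamma$. So $\Phi(\sigma a)$ is harmonic in $\sigma$, which gives (1). Assertion (2) follows from Lemma \ref{basic}(3) and dominated convergence.

Since $a$ is real, $U(z)=\im\tau(u(z,a))$ is a bounded positive harmonic function on $\mathbb D^+$, continuous up to $\Gamma$. Let $U^*$ be its boundary values on $(-1,1)$, which exist almost everywhere. The Poisson formula gives
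$$\Phi(a)=\int_{-1}^1U^*\,d\nu .$$
For $\theta+it\in\mathbb D^+$ we have $\norm{u(\theta+it,a)-u(\theta,a)}\le2\epsilon t$. By \eqref{cone} and Lemma \ref{harnack},
\begin{equation}\label{compare}
C_0^{-1}\le\frac{U(\theta+it)}{\im\tau(u(\theta,a)+i\epsilon t)}\le C_0 .
\end{equation}
Together with \eqref{nu} this proves (3). If $\Phi(a)=0$, then $U^*=0$ almost everywhere, and so $U(it)\to0$ as $t\to0$. Now \eqref{compare} with $\theta=0$ gives (4).
\end{proof}

\subsection{End of the proof of Theorem \ref{regular}}
Suppose that $\Xi_\beta$ and all its derivatives vanish at $v$. Choose $\theta_0$ and $0<\epsilon\le1$ such that $\beta>0$ on $[\theta_0-\epsilon,\theta_0+\epsilon]$. Define $\Phi$ with $v_0=v+\theta_0$.

Let $a\in C(X,\RR)$ with $\norm a<1/4$, and let $0<r\le1$. Apply Lemma \ref{disc}(3) to $\sigma a$, and take $(1-\theta^2)\sigma$ as a new variable. This gives
\begin{align*}
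0\le\int_0^r\Phi(\sigma a)\,d\sigma&\le C_0\int_{-1}^1\int_0^r\Lambda\big(v_0+\epsilon\theta+\epsilon(1-\theta^2)\sigma a\big)(1-\theta^2)\,d\sigma\,d\theta\\
&\le C_0\int_0^r\int_{-1}^1\Lambda(v_0+\epsilon\theta+\epsilon\sigma a)\,d\theta\,d\sigma\\
&\le C\int_0^r\Xi_\beta(v+\epsilon\sigma a)\,d\sigma .
\end{align*}
The last integral is $O(r^k)$ for every $k$. The first one is analytic in $r$ by Lemma \ref{disc}(1), so it vanishes identically. Hence $\Phi(a)=0$.

By Lusin's theorem, every $a\in L^\infty_\RR$ with $\norm a<1/4$ is an almost everywhere limit of continuous functions bounded by $\norm a$. So $\Phi(a)=0$ for all such $a$, by Lemma \ref{disc}(2). By Lemma \ref{disc}(4), $\Lambda$ vanishes on the ball of radius $\epsilon/4$ about $v_0$ in $L^\infty_\RR$. Theorem \ref{measurable} now shows that $g$ is rigid.\qed

\section{Proof of the main results}\label{sec proofs}

\subsection{Proof of Theorem \ref{forcing}}
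We may assume that $|I|\le1$. Choose $\beta$ supported in $I$. By Theorem \ref{regular} there is a least $k\ge0$ with $D^k\Xi_\beta(0)\ne0$. The homogeneous polynomial $a\mapsto D^k\Xi_\beta(0)(a,\dots,a)$ is continuous and not identically zero on $C(X,\RR)$. Since $V$ is dense, it is non-zero at some $a\in V$. As $\Xi_\beta\ge0$, Taylor's formula gives $c_1>0$ such that, for small $\sigma\neq0$,
$$\int_I\Lambda(\sigma a+\theta)\,d\theta\ge\Xi_\beta(\sigma a)\ge2c_1|\sigma|^k .$$
Since $\Lambda\le2K^2$, the set of $\theta\in I$ with $\Lambda(\sigma a+\theta)\ge c_1|\sigma|^k$ has measure at least $c_1|\sigma|^k/(2K^2)$. By \eqref{gap}, the theorem holds with $c=c_1/(2K^5)$.\qed

\subsection{Proof of Theorem \ref{main}}
It is enough to approximate a non-rigid $g\in\mathfrak B$. Let $V$ be the regularity class in the definition of an ample space, and let $O$ be a neighborhood of $0$ in $V$. Choose a neighborhood $O'$ of $0$ with $O'+O'\subset O$, and an open interval $I$ of constants contained in $O'$. Let $a$ be given by Theorem \ref{forcing}. For small $\sigma\ne0$ we have $\sigma a\in O'$, and $g+\sigma a+\theta$ is hyperbolic for some $\theta\in I$. Thus $g+O$ contains a hyperbolic cocycle. Since $v\mapsto g+v$ is continuous, the theorem follows.\qed

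\subsection{Proof of Theorem \ref{typical}}
For each interval with rational endpoints choose a function $\beta$ supported in it. If $\Xi_\beta(v)>0$ for all these $\beta$, then $v$ has the required property by \eqref{gap}. So it suffices to cover the zero set of one $\Xi_\beta$ in $V$ by countably many hypersurfaces.

Let $V_0\subset V$ be a countable set which is dense in $C(X,\RR)$. Suppose $\Xi_\beta(v)=0$, and let $k\ge1$ be least with $D^k\Xi_\beta(v)\ne0$. There are $a_1,\dots,a_k\in V_0$ with $D^k\Xi_\beta(v)(a_1,\dots,a_k)\ne0$. The function $Y=D^{k-1}\Xi_\beta(\cdot)(a_1,\dots,a_{k-1})$ is $C^\infty$ on $V$, and $v$ belongs to
$$\Sigma=\{v'\in V:\ Y(v')=0,\ DY(v')a_k\ne0\}.$$
By the implicit function theorem $\Sigma$ is a $C^\infty$ hypersurface. Only countably many sets $\Sigma$ arise in this way.

Each $\Sigma$ is nowhere dense. It is also a Borel set which meets every line parallel to $a_k$ in a countable set, so it is shy in the sense of \cite{HSY}. Countable unions of shy sets are shy \cite{HSY}. Hence the complement of the union of all the $\Sigma$ is residual and prevalent.\qed

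\appendix
\section{The dynamics of hyperbolic cocycles}

We prove Corollary \ref{MS}. That non-zero fiber exponents lead to atomic conditional measures is well known, see for example \cite{RW}. We give a direct argument for the full statement. Let $g$ be hyperbolic.

We first recall the local fact. Suppose that $\frac1n\ln(G^n_{0,x})'(y)\to\lambda<0$. Choose $r_0$ as in the proof of Lemma \ref{graph}, and put $\alpha_n=e^{-n\lambda/2}(G^n_{0,x})'(y)$ for $n\geq0$. If $|y'-y|\le r_0/\sup_n\alpha_n$, then by induction
$$|G^n_{0,x}(y')-G^n_{0,x}(y)|\le\alpha_n|y'-y| .$$
So a neighborhood of $y$ is exponentially contracted in forward time. In the same way, almost every point of an ergodic measure with positive exponent has a neighborhood that is exponentially contracted in backward time.

Fix $m\in\cM(g)$. A \emph{section} is a measurable function $r:X\times\TT\to\RR$, taken modulo $m$-null sets, such that
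$$g_x\big(y+r(x,y)\big)=g_x(y)+r(F(x,y)).$$
Integer constants are sections. By ergodicity the sections are totally ordered. Each section pushes $m$ forward, by $(x,y)\mapsto(x,y+r(x,y))$, to an element of $\cM(g)$. It therefore has an exponent $\lambda(r)\ne0$. By Poincar\'e recurrence, two distinct sections are almost nowhere asymptotic, in either direction of time.

Suppose $\lambda(r)<0$. Let $r^-$ and $r^+$ be the endpoints of the interval of those $s$ for which $y+s$ is exponentially asymptotic to $y+r$ in forward time. They are sections, and
$$r-1\le r^-<r<r^+\le r+1 .$$
No section other than $r$ lies strictly between them. Moreover $\lambda(r^\pm)>0$, since otherwise the local fact would make $r^\pm$ asymptotic to $r$. If $\lambda(r)>0$ we argue in backward time. Thus every section has an immediate predecessor and an immediate successor, and their exponents have the opposite sign to its own. The points between two consecutive sections converge exponentially to one of them in forward time, and to the other in backward time.

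Start from $r_0=0$ and take successors $r_0<r_1<\cdots$. This sequence reaches the section $1$. Otherwise its limit would be a section without an immediate predecessor. Since $\lambda(0)=\lambda(1)$, we have $r_{2q}=1$ for some $q\ge1$.

For $m$-almost every $(x,y)$, let $\mathcal A_x$ and $\mathcal R_x$ consist of the points $y+r_j(x,y)$ modulo $1$ with negative and positive exponent respectively. These sets do not depend on $y$. Indeed, $\mathcal R_x$ is the set of points which have no neighborhood whose length tends to $0$ in forward time, and $\mathcal A_x$ is described in the same way in backward time. They have the properties stated in Corollary \ref{MS}.

Finally, the distance from $y$ to $\mathcal A_x\cup\mathcal R_x$ tends to $0$ along every orbit over a set of full $\mu$-measure. By recurrence, every element of $\cM(g)$ is carried by these sets. Distinct ergodic measures are mutually singular, so $\cM(g)$ has at most $2q$ elements.\qed

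\end{document}
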